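\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cp}{\operatorname{cp}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title[Finite groups with small abelian subgroups]{Finite groups with small abelian subgroups\\ are almost nilpotent of class $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group whose abelian subgroups have size at most $a$ has a nilpotent subgroup of class at most $2$ and index at most $a^{O((\log\log a)^2)}$. The exponent is optimal up to one factor $\log\log a$. It follows that every finite group $G$ has an abelian subgroup of size at least $2^{(2-o(1))\sqrt{\log|G|}}$. For $p$-groups we improve the constant $\sqrt2$ in the classical bound of Miller and Burnside to $2$, and we reduce the search for the best constant to groups of class $2$.
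\end{abstract}

\maketitle

\section{Introduction}

Let $a(G)$ be the largest size of an abelian subgroup of the finite group $G$. How small can $a(G)$ be, and what does $G$ look like when it is small?

The first question has a long history. Miller and Burnside (see \cite{Burnside}) showed that a group of size $p^n$ has an abelian subgroup of size $p^k$ with $k(k+1)/2\geq n$, so that $k$ is roughly $\sqrt{2n}$ or more. Ol'shanskii \cite{Olshanskii} found groups of size $p^n$ with no abelian subgroup larger than $p^{\sqrt{8n}+O(1)}$. For arbitrary finite groups the problem was raised by Erd\H{o}s and Straus \cite{ErdosStraus}, and Pyber \cite{Pyber} proved that $a(G)\geq 2^{\varepsilon\sqrt{\log|G|}}$ for an absolute constant $\varepsilon>0$.

Ol'shanskii's groups are nilpotent of class $2$. Subgroups of this class can be much larger than abelian ones: Sabatini \cite{Sabatini} proved that there is always a nilpotent subgroup of class at most $2$ and size at least $|G|^{1/(32\log\log|G|)}$. Here we address the second question, and show that when $a(G)$ is small such a subgroup accounts for almost all of $G$.

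\begin{theorem}\label{thMain}
There is an absolute constant $C$ with the following property. Let $a\geq4$, and let $G$ be a finite group whose abelian subgroups have size at most $a$. Then $G$ has a subnormal nilpotent subgroup of class at most $2$ and index at most
$$a^{C(\log\log a)^2}.$$
\end{theorem}

In particular, if $\log a(G)=o(\log|G|/(\log\log|G|)^2)$, then $G$ has a nilpotent subgroup of class at most $2$ and size $|G|^{1-o(1)}$.

By Ol'shanskii's examples, ``class at most $2$'' cannot be replaced by ``abelian''. Moreover, the solvable subgroups of $\Sym(n)$ have size at most $24^{(n-1)/3}$ \cite{Dixon}, so the exponent has to grow at least as fast as $\log\log a$. We do not know whether the second factor $\log\log a$ is needed.

Theorem \ref{thMain} also gives new information on the first question.

\begin{corollary}\label{corAbelian}
Every finite group $G$ of size at least $4$ has an abelian subgroup of size at least
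$$2^{\,2\sqrt{\log|G|}-O((\log\log|G|)^2)}.$$
Every group of size $p^n$, with $p$ prime and $n\geq2$, has an abelian subgroup of size at least $p^{\,2\sqrt n-O((\log n)^2)}$.
\end{corollary}

To the best of our knowledge, the constant $\sqrt2$ of Miller and Burnside had not been improved before. We do not close the gap between $2$ and $\sqrt8$, but Remark \ref{remFinal} shows that only groups of class $2$ matter for this problem.

Another measure of commutativity is the probability $\cp(G)$ that two random elements of $G$ commute. It turns out that small abelian subgroups force this probability to be large.

\begin{corollary}\label{corCP}
Under the hypotheses of Theorem \ref{thMain}, we have $\cp(G)\geq a^{-O((\log\log a)^2)}$.
\end{corollary}

The classification of the finite simple groups is used only to pass from nilpotent groups to arbitrary groups. Throughout, $\log$ means $\log_2$, and the constants implied by $O(\cdot)$ are absolute.

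\section{Proof of Theorem \ref{thMain}}

All groups are finite. We write $\gamma_j(G)$ for the terms of the lower central series, $F(G)$ for the Fitting subgroup, and $\widehat A$ for the group of linear characters of an abelian group $A$. For $x\in G$, the commutators $[x,y]=x^{-1}y^{-1}xy$ with $y\in G$ generate a normal subgroup $[x,G]$.

The main work concerns $p$-groups, where we first find a metabelian subgroup of small index and then lower its class to $2$. Two known results are needed. Part (a) is due to Isaacs and Passman \cite{IsaacsPassman} (see \cite[Theorem 12.26]{IsaacsCT}), and part (b) to Chermak and Delgado \cite{ChermakDelgado} (see \cite[Theorem 1.41]{IsaacsFGT}).

\begin{lemma}\label{lemKnown}
\leavevmode
\begin{itemize}
\item[(a)] A $p$-group whose irreducible complex characters have degree at most $b$ has an abelian subgroup of index at most $b^4$.
\item[(b)] A group with an abelian subgroup of index $m$ has a characteristic abelian subgroup of index at most $m^2$.
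\end{itemize}
\end{lemma}

For a $p$-group $P$, let $d_j(P)$ be the least value of $|\gamma_j(P):A|$, where $A\leqslant\gamma_j(P)$ is abelian and normal in $P$. Our main idea is that a large representation of $\gamma_j(P)$ shows how to reduce $d_j(P)$ by a fixed power, at a cost which depends only on $a(P)$.

\begin{lemma}\label{lemKey}
Let $P$ be a $p$-group, let $j\geq2$, and suppose that $\gamma_{2j-1}(P)$ is abelian. Then there is $H\leqslant P$ such that
$$|P:H|\leq a(P)^2\qquad\text{and}\qquad d_j(H)\leq d_j(P)^{7/8}.$$
\end{lemma}

\begin{proof}
Put $R=\gamma_j(P)$ and $d=d_j(P)$. Let $A\leqslant R$ be an abelian normal subgroup of $P$ with $|R:A|=d$. Characteristic subgroups of $R$ are normal in $P$, so by Lemma \ref{lemKnown} there is an irreducible $\mathbb CR$-module $W$ with $\dim W\geq d^{1/8}$.

Choose $\mu\in\widehat A$ whose eigenspace $W_1\leqslant W$ is non-zero, and let $P_1$ be the stabilizer of $\mu$ in $P$. Then $R\cap P_1$ preserves $W_1$. The group $D=\gamma_{2j-1}(P)\cap P_1$ is abelian, normal in $P_1$, and contained in $R\cap P_1$. Choose $\nu\in\widehat D$ whose eigenspace $W_2$ in $W_1$ is non-zero, and let $H$ be the stabilizer of $\nu$ in $P_1$. We have $|P:H|\leq|A||D|\leq a(P)^2$.

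The subgroup $\gamma_j(H)\leqslant R\c���H$ preserves $W_2$, and
$$\gamma_j(H)'\leqslant\gamma_{2j}(H)=[\gamma_{2j-1}(H),H]\leqslant[D,H]\leqslant\ker\nu .$$
So $\gamma_j(H)$ induces an abelian group on $W_2$. Since $A$ acts on $W_2$ by scalars, the group $\gamma_j(H)A$ stabilizes a line of $W$. The translates of this line under $R$ span $W$, and hence $|R:\gamma_j(H)A|\geq\dim W\geq d^{1/8}$. Finally $\gamma_j(H)\cap A$ is abelian and normal in $H$, so
$$d_j(H)\leq|\gamma_j(H):\gamma_j(H)\cap A|=|\gamma_j(H)A:A|\leq d^{7/8}.\qedhere$$
\end{proof}

To deal with metabelian groups, we cover the derived subgroup of a large subgroup using very few elements. The proof adapts to groups the familiar device of choosing a matrix of maximal rank in a linear space of matrices (compare \cite{Flanders}).

\begin{lemma}\label{lemCover}
Let $u\geq1$ be an integer, and let $P$ be a $p$-group whose conjugacy classes have size at most $p^u$. Then there are $H\leqslant P$ and $x_1,\dots,x_r\in P$, with $r\leq1+\log u$, such that
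$$|P:H|\leq p^{2u}\qquad\text{and}\qquad H'\leqslant[x_1,P]\cdots[x_r,P].$$
\end{lemma}

\begin{proof}
We use induction on $u$. We may assume that $P$ is non-abelian, and that some $x\in P$ has exactly $p^u$ conjugates. Put $U=[x,P]$ and $M=C_P(x)$. We claim that the conjugacy classes of $M/(M\cap U)$ have size at most $p^{u/2}$.

Fix $y\in M$, and set
$$K=\{g\in P:[y,g]\in U\},\qquad e=|P:K|,\qquad f=|M:M\cap K|.$$
Then $f\leq e$, and $f$ is the size of the class of the image of $y$ in $M/(M\cap U)$. As $x$ is central modulo $U$, both $C_P(y)$ and $C_P(xy)$ lie in $K$, and each has index at most $p^u/e$ in $K$. Their intersection lies in $M\cap K$. Therefore
$$\frac{p^uf}{e}=|K:M\cap K|\leq\frac{p^{2u}}{e^2}.$$
This gives $f^2\leq ef\leq p^u$, and the claim follows.

If $u=1$, then $M'\leqslant U$, and we take $H=M$ and $x_1=x$. Otherwise we apply induction to $M/(M\cap U)$, with $\lfloor u/2\rfloor$ in place of $u$. This gives a subgroup $H$ of index at most $p^u$ in $M$, and at most $\log u$ elements $x_i\in M$, such that $H'\leqslant U\prod_i[x_i,M]$. It remains to add $x$ to these elements.
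\end{proof}

For a $p$-group $P$, define $u(P)$ by $p^{u(P)}=|P':P'\cap Z(P)|$. Thus $u(P)=0$ if and only if $P$ has class at most $2$.

\begin{lemma}\label{lemMeta}
Let $P$ be a metabelian $p$-group with $u=u(P)\geq1$. Then there is $H\leqslant P$ such that
$$|P:H|\leq p^{11u(1+\log u)}\qquad\text{and}\qquad u(H)\leq 8u/9.$$
\end{lemma}

\begin{proof}
Put $D=P'$, $Z=D\cap Z(P)$, $r=\lfloor1+\log u\rfloor$ and $t=9r$. Characters in the same $P$-orbit on $\widehat D$ agree on $Z$, so these orbits have size at most $p^u$.

Let $P_0=P$. For $i=1,\dots,t$, choose $\mu_i\in\widehat D$ with a $P_{i-1}$-orbit of largest size, and let $P_i$ be the stabilizer of $\mu_i$ in $P_{i-1}$. Put $K=P_t$. Then $D\leqslant K$ and $|P:K|\leq p^{tu}$. A $K$-orbit on $\widehat D$ has size at most $|P_{i-1}:P_i|$ for each $i$, and so
\begin{equation}\label{eqOrbits}
\text{every $K$-orbit on $\widehat D$ has size at most $|P:K|^{1/t}$.}
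\end{equation}
We will find $H$ with index at most $p^{2u}$ in $K$, which gives the required bound on $|P:H|$.

The conjugacy classes of $K/Z$ have size at most $|D:Z|=p^u$. By Lemma \ref{lemCover} there are a subgroup $H_1$ of index at most $p^{2u}$ in $K$, and $x_1,\dots,x_r\in K$, such that
$$H_1'\leqslant U:=Z\,[x_1,P]\cdots[x_r,P]\leqslant D.$$
If $|U:Z|\leq p^{8u/9}$, then $u(H_1)\leq8u/9$ and we take $H=H_1$. So assume that $|D:U|\leq p^{u/9}$.

Let $M$ be the subgroup of all $z\in P$ such that $[x_i,z]\in Z$ for every $i$. Its index is at most $p^{ru}$. Take $z\in M$, $y\in P$ and $x\in\{x_1,\dots,x_r\}$, and put $d=[y,z]\in D$. Since $x^z\in xZ$ and $D$ is abelian,
$$[x,y]^z=[x,yd]=[x,d]\,[x,y].$$
Now $x$ fixes each $\mu_l$, so $\mu_l([x,d])=1$. It follows that $\mu_l(w^z)=\mu_l(w)$ for all the generators $w$ of $U$, and hence for all $w\in U$. Thus the $M$-orbit of $\mu_l$ has size at most $|D:U|$, and
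$$|P:K|\leq|P:M|\,|D:U|^t\leq p^{ru+tu/9}=p^{2tu/9}.$$
By \eqref{eqOrbits}, all the $K$-orbits on $\widehat D$ have size at most $p^{2u/9}$.

Consider the semidirect product $D\rtimes(K/D)$. Both factors are abelian, so its irreducible character degrees are the sizes of these orbits. By Lemma \ref{lemKnown}(a) it has an abelian subgroup $B$ of index at most $p^{8u/9}$. Define $H\leqslant K$ by $H/D=B\cap(K/D)$. Then $|K:H|\leq p^{8u/9}$, and $H$ centralizes $B\cap D$. Since $H'\leqslant D$, we obtain
$$p^{u(H)}\leq|D:B\cap D|\leq p^{8u/9}.\qedhere$$
\end{proof}

These lemmas give the theorem for $p$-groups.

\begin{lemma}\label{lemPgroups}
A group $P$ of size $p^n$, with $n\geq2$, has a subgroup of class at most $2$ and index at most $a(P)^{O((\log n)^2)}$.
\end{lemma}

\begin{proof}
Put $j_i=2^i+1$, so that $j_0=2$ and $j_{i+1}=2j_i-1$. Suppose that $K\leqslant P$ and that $\gamma_{j_{i+1}}(K)$ is abelian. This property passes to subgroups, so we may apply Lemma \ref{lemKey} with $j=j_i$ as often as we like. Since $(7/8)^6<1/2$, after $\lceil6\log n\rceil$ applications we reach a subgroup $L$ with $d_{j_i}(L)<p$. Then $\gamma_{j_i}(L)$ is abelian, and $|K:L|\leq a(P)^{2\lceil6\log n\rceil}$.

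For $i=\lceil\log n\rceil$ we have $\gamma_{j_i}(P)=1$. Descending from this value to $i=0$, we find a metabelian subgroup $M$ of index at most $a(P)^{O((\log n)^2)}$.

Put $u=u(M)$, and note that $u\leq n$ and $p^u\leq|M'|\leq a(P)$. Repeated use of Lemma \ref{lemMeta} gives $H\leqslant M$ with $u(H)=0$ and
$$\log_p|M:H|\leq11(1+\log n)\sum_{i\geq0}(8/9)^iu=99(1+\log n)u .$$
Thus $|M:H|\leq a(P)^{O(\log n)}$, and we are done.
\end{proof}

We know of no solvable groups that require an unbounded exponent.

\begin{conjecture}\label{conjSolvable}
There is an absolute constant $C$ such that every solvable group $G$ has a nilpotent subgroup of class at most $2$ and index at most $a(G)^C$.
\end{conjecture}

This would imply \cite[Conjecture 6]{Sabatini}, which is a form of Pyber's Problem 14.76 in \cite{Kourovka}.

For an arbitrary group we must bound the index of the Fitting subgroup. As in \cite{Pyber} and \cite{Sabatini}, we treat separately the solvable radical and the socle of the quotient by it. The difficulty here is that abelian sections of $G$ can be far larger than $a(G)$. The next lemma controls the sections that act coprimely.

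We will use the following standard fact. If a subgroup is minimal among those which map onto a given nilpotent group, then the kernel lies in its Frattini subgroup. Hence every nilpotent section is a quotient of a nilpotent subgroup whose size has the same prime divisors.

\begin{lemma}\label{lemCoprime}
Let $Q\neq1$ be a $q$-group with $|Q:\Phi(Q)|=q^d$. Then every nilpotent $q'$-section of $\Aut(Q)$ has size at most $a(Q)^{2(1+\log d)}$.
\end{lemma}

\begin{proof}
We first show that an abelian $q'$-subgroup $A$ of $\Aut(Q)$ has size at most $a(Q)^2$. By Thompson's critical subgroup theorem \cite[Theorem 5.3.11]{Gorenstein}, $A$ acts faithfully on a characteristic subgroup $T$ of $Q$ such that $V=T/Z$ is elementary abelian, where $Z=Z(T)$. Put $B=C_A(Z)$. The abelian group $A/B$ acts faithfully and coprimely on $Z$, so $|A:B|\leq|Z|$. Also $B$ acts faithfully on $V$, and commutation gives an alternating bilinear map $c:V\times V\to Z$ which is invariant under $B$.

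Choose irreducible $B$-submodules $W_1,\dots,W_m$ of $V$ which represent the constituents of $V$ up to isomorphism and duality. Then $B$ acts faithfully on their direct sum, and $c(W_i,W_j)=0$ for $i\neq j$. We claim that each $W_i$ has a subspace $U_i$ such that $c(U_i,U_i)=0$ and $|B:C_B(W_i)|\leq|U_i|^2$.

We may identify $W_i$ with a field $\F_q[\beta]$, on which $B$ acts as multiplication by the powers of $\beta$. If $c(W_i,W_i)=0$, take $U_i=W_i$. Otherwise the identity $c(\beta x,y)=c(x,\beta^{-1}y)$ shows that $\beta\mapsto\beta^{-1}$ defines a field automorphism. It has order $2$, because $\dim W_i>1$. Let $U_i$ be its fixed field. The order of $\beta$ divides $|U_i|+1$, so it is at most $|U_i|^2$. For $x,y\in U_i$ we have $c(x,y)=c(1,xy)=c(y,x)$, which forces $c(x,y)=0$ if $q$ is odd. If $q=2$, then $xy=z^2$ for some $z\in U_i$, and $c(x,y)=c(z,z)=0$. The claim is proved.

The preimage in $T$ of $U=\bigoplus_iU_i$ is abelian, and so $|A|\leq|Z||U|^2\leq a(Q)^2$.

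Now let $X$ be a nilpotent $q'$-subgroup of $\Aut(Q)$, and let $A$ be a maximal abelian normal subgroup of $X$, so that $C_X(A)=A$. The group $A$ acts faithfully on $Q/\Phi(Q)$. Over the algebraic closure of $\F_q$ it acts diagonally, with at most $d$ distinct characters. These characters generate the character group of $A$, and are permuted by $X$. At most $\log|A|$ of them suffice to generate, and an element of $X$ which fixes these centralizes $A$. Therefore $|X:A|\leq d^{\log|A|}=|A|^{\log d}$, and the lemma follows.
\end{proof}

We also need some information on simple groups; see \cite{KleidmanLiebeck} for the facts used in the proof. Call a non-abelian simple group {\bfseries large} if it is classical and the corresponding algebraic group has rank at least $30$.

\begin{lemma}\label{lemSimple}
Let $S$ be a non-abelian simple group.
\begin{itemize}
\item[(a)] If $S$ is not large, then for every prime $q$ there is an abelian $q'$-subgroup $B$ of $S$ with
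$$\log|S|=O(\log|B|\cdot\log\log|S|).$$
Moreover, every quasisimple cover of $S$ has an abelian subgroup whose image $B$ in $S$ satisfies this estimate.
\item[(b)] If $S$ is large, then it has a nilpotent subgroup $U$ with $\log|S|=O(\log(1/\cp(U)))$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Any finite set of groups can be handled with subgroups of prime order. In $\Alt(m)$ we use the subgroups generated by $\lfloor m/3\rfloor$ disjoint $3$-cycles or by $\lfloor m/5\rfloor$ disjoint $5$-cycles. They lift to every cover when $m\geq8$.

Let $S$ be of Lie type and bounded rank, in characteristic $p$. With finitely many exceptions, $S$ has an abelian $p$-subgroup (the center of a root subgroup) and an abelian $p'$-subgroup (a maximal torus) whose sizes are at least a fixed positive power of $|S|$. Again with finitely many exceptions, the Schur multiplier is a $p'$-group, so the first of these subgroups lifts to every cover.

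(b) If the rank is $r$, then $S$ contains a central quotient of $\mathrm{SL}_m(\F)$, where $m\geq r/2$ and $\log|S|=O(r^2\log|\F|)$. Put $n=\lfloor m/3\rfloor\geq5$. Then $S$ contains a copy $U$ of the group of block unitriangular $3\times3$ matrices with $n\times n$ blocks over $\F$. Here $\cp(U)$ is the probability that $X_1Y_2=X_2Y_1$ for four independent random $n\times n$ matrices. By orthogonality of additive characters,
$$\cp(U)=|\F|^{-n^2}\sum_{L\in M_n(\F)}|\F|^{-2n\operatorname{rank}L}\leq(n+1)|\F|^{-n^2}\leq|\F|^{-n^2/2},$$
because at most $|\F|^{2ni}$ matrices have rank $i$.
\end{proof}

Finally, if $H\leqslant G$ has class at most $2$, then $H'$ is abelian and
\begin{equation}\label{eqCP}
\cp(G)\geq\frac{\cp(H)}{|G:H|^2}\geq\frac1{|G:H|^2\,|H'|}\geq\frac1{|G:H|^2\,a(G)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thMain}]
Put $k=\log a\geq2$. Pyber's theorem \cite{Pyber} gives $\log|G|=O(k^2)$. If $N\leqslant G$ is nilpotent, then $a(N)$ is the product of the numbers $a(P)$ over its Sylow subgroups $P$. So Lemma \ref{lemPgroups} shows that
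\begin{equation}\label{eqNilpotent}
\text{every nilpotent $N\leqslant G$ has a subgroup of class at most $2$ and index $2^{O(k(\log k)^2)}$.}
\end{equation}
Every subgroup of $F=F(G)$ is subnormal in $G$, so it suffices to prove that $\log|G:F|=O(k(\log k)^2)$.

For each prime $q$, let $Q_q$ be the Sylow $q$-subgroup of $F$, and let $e_q$ be the largest size of a nilpotent $q'$-section of $\Aut(Q_q)$. Since $\prod_qa(Q_q)\leq a$, Lemma \ref{lemCoprime} gives
\begin{equation}\label{eqSections}
\sum_q\log e_q=O(k\log k).
\end{equation}

Let $E$ be the product of the components of $G$, that is, of its quasisimple subnormal subgroups. Distinct components commute. Choosing a non-central element in each, we see that there are at most $k$ of them. So the kernel of the action of $G$ on the set of components has index at most $2^{k\log k}$. This kernel has the same Fitting subgroup and the same components as $G$, and we replace $G$ by it. Then $G/EC_G(E)$ is solvable, because outer automorphism groups of simple groups are solvable.

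Let $R$ be the solvable radical of $G$, so that $F=F(R)$, and put $F_2/F=F(R/F)$. Let $K_q$ be the preimage in $F_2$ of the largest normal $q$-subgroup of $F_2/C_{F_2}(Q_q)$. Then $F\leqslant K_q$, and $F_2/K_q$ is a nilpotent $q'$-section of $\Aut(Q_q)$. By Gasch\"utz's theorem, $F/\Phi(R)$ is a faithful completely reducible $R/F$-module. The normal subgroup $\bigcap_qK_q$ induces a $q$-group on the $q$-part of this module for every $q$. So it acts trivially, and equals $F$. Hence $|F_2:F|\leq\prod_qe_q$. By the theorem of P\'alfy and Wolf \cite[Theorem 3.5]{ManzWolf}, a solvable group $X$ satisfies $|X|\leq|F(X)|^{13/4}$. Applying this to $R/F$, and using \eqref{eqSections}, we get
\begin{equation}\label{eqRadical}
\log|R:F|=O(k\log k).
\end{equation}

We now use bars for images in $\overline G=G/R$. The socle of $\overline G$ is a product $S_1\times\dots\times S_t$ of non-abelian simple groups. Suppose that $S_i$ is not the image of a component of $G$. Then $S_i\leqslant\overline{C_G(E)}$, because $G/EC_G(E)$ is solvable. We claim that there is a prime $q_i$ with $S_i\not\leqslant\overline{C_G(Q_{q_i})}$. Indeed, if the perfect group $S_i$ lies in the images of several normal subgroups of $G$, then by taking commutators we see that it lies in the image of their intersection. So otherwise $S_i\leqslant\overline{C_G(EF)}$, which is impossible since $C_G(EF)\leqslant F$.

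For each prime $q$, the product of the $S_i$ with $q_i=q$ meets $\overline{C_G(Q_q)}$ trivially. It is therefore isomorphic to a section of $\Aut(Q_q)$.

Choose $B_i\leqslant S_i$ as follows. If $S_i$ is the image of a component, let $B_i$ be a largest image of an abelian subgroup of that component. Otherwise, let $B_i$ be a largest abelian $q_i'$-subgroup of $S_i$. All the $B_i$ are non-trivial. The product of those of the first kind is the image of an abelian subgroup of $G$, and the product of those with $q_i=q$ has size at most $e_q$. By \eqref{eqSections},
$$t\leq\sum_i\log|B_i|\leq k+\sum_q\log e_q=O(k\log k).$$
Lemma \ref{lemSimple}(a) now shows that the sum of $\log|S_i|$ over the factors which are not large is $O(k(\log k)^2)$.

For each large $S_i$ take a subgroup $U_i$ as in Lemma \ref{lemSimple}(b). The direct product of the $U_i$ is a nilpotent section of $G$, so it is a quotient of a nilpotent subgroup $N$. The commuting probability does not decrease on passing to a quotient. By \eqref{eqNilpotent} and \eqref{eqCP},
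$$\prod_i\cp(U_i)\geq\cp(N)\geq2^{-O(k(\log k)^2)}.$$
So the sum of $\log|S_i|$ over the large factors is also $O(k(\log k)^2)$.

The group $\overline G$ acts faithfully on its socle, and $|\Aut(S_i)|\leq|S_i|^2$. Hence
$$\log|G:R|\leq\log t!+2\sum_i\log|S_i|=O(k(\log k)^2).$$
Together with \eqref{eqRadical}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{corAbelian} and \ref{corCP}]
Corollary \ref{corCP} follows from Theorem \ref{thMain} and \eqref{eqCP}.

Let $H$ be a $p$-group of class at most $2$, and let $A$ be a maximal abelian subgroup. Then $A$ is normal and self-centralizing, and it contains $Z=Z(H)$. Commutation embeds $H/A$ in $\Hom(A/Z,Z)$. If $|A|=p^m$ and $|Z|=p^z$, this gives
\begin{equation}\label{eqClassTwo}
\log_p|H|\leq m+z(m-z)\leq m+m^2/4.
\end{equation}
Now let $|P|=p^n$ and $a(P)=p^k$. By Lemma \ref{lemPgroups} and \eqref{eqClassTwo},
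$$n\leq k^2/4+O(k(\log n)^2)\leq\bigl(k/2+O((\log n)^2)\bigr)^2,$$
which is the second assertion of Corollary \ref{corAbelian}.

For the first assertion put $k=\log a(G)$. Summing \eqref{eqClassTwo} over the Sylow subgroups, we see that every nilpotent subgroup $H$ of $G$ of class at most $2$ satisfies $\log|H|\leq k+k^2/4$. Theorem \ref{thMain} then gives
$$\log|G|\leq k^2/4+O(k(\log\log|G|)^2),$$
and we conclude as before.
\end{proof}

\begin{remark}\label{remFinal}
Let $f_p(k)$ be the largest $n$ such that some group $P$ of size $p^n$ has $a(P)\leq p^k$, and define $g_p(k)$ in the same way for groups of class at most $2$. Lemma \ref{lemPgroups}, inequality \eqref{eqClassTwo} and Ol'shanskii's examples give, for $k\geq2$,
$$g_p(k)\leq f_p(k)\leq g_p(k)+O(k(\log k)^2),\qquad k^2/8-O(k)\leq g_p(k)\leq k^2/4+k.$$
In particular $f_p(k)/g_p(k)\to1$ as $k\to\infty$, uniformly in $p$. Thus the problem of the smallest possible value of $a(P)$, discussed in \cite{EberhardSabatini}, has the same asymptotic answer for all $p$-groups as for those of class $2$. What is left is a question about isotropic subgroups of alternating bilinear maps.
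\end{remark}

\end{document}
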